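\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\QQ{{\bf Q}}
\def\CC{{\bf C}}
\def\FF{{\bf F}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{Clm}{Claim}
\newtheorem{Ex}[Thm]{Example}

\title{Quasi-isometric embeddings of symmetric spaces and affine buildings when the rank increases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fisher and Whyte asked when a symmetric space embeds quasi-isometrically into one of larger rank.
We show that if an irreducible symmetric space or Bruhat--Tits building of rank $k \geq 2$
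embeds into a product of such spaces, of arbitrary ranks, then some factor has rank at least $k$
and is defined over a local field of the same type as the source.
In particular, an irreducible symmetric space of higher rank embeds into no Bruhat--Tits building over a local field,
and an irreducible building of this kind and of higher rank embeds into no symmetric space.
This answers the question completely for embeddings of $\SL_n(\RR)$, $\SL_n(\QQ_p)$ and $\SL_n(\FF_p((t)))$, $n \geq 3$,
into products of special linear groups over local fields.
The proof takes place in the ordered set of norms that lies over a building of type A.
\end{abstract}

Keywords: Quasi-isometric embedding, symmetric space, affine building, uniform modular lattice

\section{Introduction}

Let $F$ be a local field, and let ${\bf G}$ be a connected almost $F$-simple algebraic group of $F$-rank $k \geq 1$.
The group ${\bf G}(F)$ acts on a {\em symmetric space} if $F$ is $\RR$ or $\CC$, and on a {\em Bruhat--Tits building}~\cite{BruhatTits} otherwise.
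We call either of them an {\em irreducible space of rank $k$ over $F$}, and write $X_n(F)$ for the space of $\SL_n(F)$, which has rank $n-1$.
Every local field is a finite extension of one of $\RR$, $\QQ_p$, $\FF_p((t))$, which we call its {\em type}.

Quasi-isometries between spaces of higher rank are rigid, by Kleiner and Leeb~\cite{KL} and Eskin and Farb~\cite{EF}.
Fisher and Whyte~\cite{FW} extended much of this rigidity to quasi-isometric embeddings between spaces of {\em equal} rank, and also found exotic embeddings.
In \cite[Section 5]{FW} they ask: {\em when do quasi-isometric embeddings exist when rank increases?}
As a first test, they ask whether an embedding of $X$ into $Y \times \RR^d$ forces an embedding of $X$ into $Y$.
For a source of rank one, a large target leaves no obstruction at all:

\begin{Thm}[{\cite{BDS}, \cite[Corollary 1.2]{BN}}]\label{thm:rankone}
	An irreducible space of rank one embeds quasi-isometrically into $X_n(K)$ for every local field $K$ and all large $n$.
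\end{Thm}

(The cited result is stated for hyperbolic groups, and a space of rank one is quasi-isometric to such a group.)
We show that the situation in higher rank is the opposite one.
Both the rank of the source and the type of its field must be found in a single factor of the target, however large the target is.

\begin{Thm}\label{thm:main}
	Let $X$ be an irreducible space of rank $k \geq 2$ over $F$, and let $Y_1,\ldots,Y_m$ be irreducible spaces over local fields $K_1,\ldots,K_m$.
	If $X$ embeds quasi-isometrically into $Y_1 \times \cdots \times Y_m \times \RR^d$,
	then there is an index $i$ such that $Y_i$ has rank at least $k$ and $K_i$ has the same type as $F$.
\end{Thm}

For instance, there is no quasi-isometric embedding of $X_3(\RR)$ into $X_n(\QQ_p)$, of $X_3(\QQ_p)$ into $X_n(\RR)$,
or of $X_3(\QQ_2)$ into $X_n(\QQ_3)$ or $X_n(\FF_2((t)))$, for any $n$.
Neither does $X_4(\RR)$ embed into any power of $X_3(\RR)$.
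In the following three situations the necessary condition is also sufficient, so that the question of Fisher and Whyte is answered completely.

\begin{Thm}\label{thm:iff}
	\begin{itemize}
		\item[{\rm (1)}] An irreducible space $X$ over $F$ embeds quasi-isometrically into $X_n(K)$ for some $n$
		if and only if $X$ has rank one or $K$ has the same type as $F$.
		\item[{\rm (2)}] Let $F$ be $\RR$, $\QQ_p$ or $\FF_p((t))$, and let $n \geq 3$.
		Then $X_n(F)$ embeds quasi-isometrically into $X_{n_1}(K_1) \times \cdots \times X_{n_m}(K_m) \times \RR^d$
		if and only if, for some $i$, we have $n_i \geq n$ and $K_i$ is of type $F$.
		\item[{\rm (3)}] $X_3(\RR)$ embeds quasi-isometrically into a product $Y_1 \times \cdots \times Y_m \times \RR^d$ as in Theorem~\ref{thm:main}
		if and only if some $Y_i$ is a symmetric space of rank at least two.
	\end{itemize}
\end{Thm}

In (2) and (3) the factor $\RR^d$ can be dropped, so the test question has a positive answer there.
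The cases that we leave open are described in Section~\ref{sec:concluding}.

The closest earlier work is \cite{FW}, together with its extension to reducible spaces by Nguyen~\cite{Nguyen}.
The rigidity results there rest on the structure of quasi-flats of maximal dimension, which is not available once the rank increases.
For increasing rank there are many constructions, by Brady and Farb~\cite{BF}, by Fisher and Whyte, and by Bensaid and Nguyen~\cite{BN}.
The total rank cannot decrease, even under coarse embeddings if the source has no Euclidean factor~\cite{Bensaid}.
We know of no earlier result that distinguishes the fields when the rank of the target is unrestricted.

Our substitute for the quasi-flat theorem is stated in the language of Hirai~\cite{Hirai}.
He replaces a building of type A by an ordered set lying over it, a {\em uniform modular lattice}, which carries an order-preserving shift.
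Apartments become {\em skeletons}, and two comparable elements are shown to be equal by comparing their values under a valuation.
We embed each factor of the target into such an ordered set, the set of norms on a vector space.
Coarse differentiation and matrix estimates, ending with a quantitative form of the comparison argument, then show that, at a suitable scale, most flats of $X$ are mapped close to skeletons.
Passing from flat to flat along a commutator of root elements yields an approximate homomorphism from $F$ to a unipotent group over $K_i$.
It cannot be trivial in all factors, and this gives Theorem~\ref{thm:main}.

Several other ideas are borrowed.
The choice of scale is coarse differentiation in the style of Eskin, Fisher and Whyte~\cite{EFW}.
Differentiating along generating directions in order to control a commutator goes back to Pansu~\cite{Pansu}; see also \cite{CK}.
Holonomy between flats is used by Bader, Caprace and L\'ecureux~\cite{BCL} to study linear representations of lattices in buildings,
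and the order on norms is used for metric purposes by Haettel~\cite{Haettel}.
The last step combines the self-correction argument of Blum, Luby and Rubinfeld~\cite{BLR} with the stability argument of Hyers~\cite{Hyers}.

Section~\ref{sec:pre} collects the facts on norms and algebraic groups that we need.
Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:iff}.
Section~\ref{sec:concluding} discusses what remains open.

\section{Preliminaries}\label{sec:pre}

We refer to \cite{GI,Parreau} for norms, to \cite{BH} for CAT(0) spaces, and to \cite{BorelTits,Steinberg} for algebraic groups.

\subsection{Basic notation}
A local field carries its usual absolute value $|\cdot|$, which satisfies the triangle inequality.
For a vector or a matrix, $\|\cdot\|$ is the largest absolute value of an entry.
The unit vectors of $\RR^k$ are $e_1,\ldots,e_k$, and ${\bf 1}$ is their sum.
A map $f$ between metric spaces is a {\em quasi-isometric embedding} if there is $L \geq 1$ with
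$L^{-1}d(x,y) - L \leq d(f(x),f(y)) \leq L d(x,y) + L$ for all $x,y$.
The word {\em measure} refers to a fixed Haar measure. All groups on which we use it are unimodular.

\subsection{The ordered set of norms}\label{subsec:norms}

Let $K$ be a local field. For $M \in \GL_N(K)$ and $p \in \RR^N$, define a norm $\langle M,p \rangle$ on $K^N$ as follows.
Its value at $v$ is the $\ell^2$-norm (if $K$ is archimedean) or the $\ell^\infty$-norm (otherwise) of the vector
\[
\left( \exp(p_a)\, |(M^{-1}v)_a| \right)_{a=1,\ldots,N}.
\]
Let ${\cal N} = {\cal N}(K^N)$ be the set of all these norms.
We write $x \preceq y$ if $x(v) \leq y(v)$ for all $v$, and put $x^{+t} := \exp(t)\, x$ for $t \in \RR$.
The order and the shift define a metric
\[
d(x,y) := \min \{ t \geq 0 \mid x \preceq y^{+t},\ y \preceq x^{+t} \}.
\]
For fixed $M$, the set $\{\langle M,p\rangle \mid p \in \RR^N\}$ is called a {\em skeleton}.
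On it, $\preceq$ is the vector order and the shift is $p \mapsto p + t{\bf 1}$.
A {\em line} is a map $t \mapsto \langle M, p + t\sigma \rangle$, and $\sigma \in \RR^N$ is its {\em slope}.

\begin{Ex}
	Let $K$ be non-archimedean with value group $\exp(c\ZZ)$, where $c > 0$.
	The norms $\langle M,p \rangle$ with $p \in c\ZZ^N$ correspond, through their unit balls, to the free modules of rank $N$ in $K^N$ over the valuation ring.
	They form the opposite of the uniform modular lattice of \cite[Example 3.3]{Hirai}.
	Its ascending operator is $x \mapsto x^{+c}$, and its quotient by this operator is the vertex set of $X_N(K)$.
\end{Ex}

In the archimedean case ${\cal N}$ is not a lattice, but the following standard properties hold for every $K$.
\begin{itemize}
	\item[(sk)] Any two norms $x,y$ lie in a common skeleton, say $x = \langle M,p\rangle$ and $y = \langle M,q \rangle$.
	\item[(pos)] The decreasing rearrangement $\sigma(x,y)$ of $q - p$ is given by
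	\[
	\sigma(x,y)_a = \max_{\dim W = a}\ \min_{0 \neq v \in W} \log \frac{y(v)}{x(v)}.
	\]
	We call it the {\em relative position}. We have $d(x,y) = \|\sigma(x,y)\|$ and $\|\sigma(x,y) - \sigma(x',y')\| \leq d(x,x') + d(y,y')$.
	\item[(val)] The function $\vol \langle M,p \rangle := \sum_a p_a - \log |\det M|$ is well defined on ${\cal N}$,
	and $\vol y - \vol x = \sum_a \sigma(x,y)_a$. In particular $|\vol y - \vol x| \leq N d(x,y)$.
	\item[(geo)] The Euclidean length $d_2(x,y)$ of $\sigma(x,y)$ is a CAT(0) metric on ${\cal N}$. Its constant speed geodesics are the segments of lines.
\end{itemize}
The function $\vol$ plays the role of the valuation in \cite{Hirai}.
By (pos) and (val), the rank-comparison argument of that paper takes the following quantitative form.
\begin{itemize}
	\item[(rc)] If $x \preceq y$, then $d(x,y) \leq \vol y - \vol x$.
\end{itemize}
Finally, the order between two skeletons can be read from the transition matrix. One sees this by evaluating at the columns of $M'$.
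\begin{itemize}
	\item[(ord)] If $\langle M,p \rangle \preceq \langle M',p' \rangle^{+t}$, then $T = M^{-1}M'$ satisfies $|T_{ac}| \leq \exp(p'_c - p_a + t)$ for all $a,c$.
	Conversely, these inequalities imply $\langle M,p \rangle \preceq \langle M',p' \rangle^{+(t + \log N)}$.
\end{itemize}

\subsection{Simple groups over local fields}\label{subsec:groups}

Let $X$ be the irreducible space of $G = {\bf G}(F)$, of rank $k$, with a base point $o$.
Fix a faithful representation ${\bf G} \subseteq \SL_N$ and a norm $x_0 \in {\cal N}(F^N)$. Put $\ell(g) := d(x_0,gx_0)$.
Up to a bounded error, $\ell(g)$ equals $\log \max(\|g\|,\|g^{-1}\|)$.
The group $G$ acts cocompactly on $X$.
The Cartan decomposition says that $G = \Omega\, {\bf S}(F)\, \Omega$ for a maximal split torus ${\bf S}$ and a compact set $\Omega$.
It gives the following two facts, the first of which also holds for representations with finite kernel.
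\begin{itemize}
	\item[(G1)] $d_X(go,ho)$ and $\ell(g^{-1}h) = d(gx_0,hx_0)$ agree up to multiplicative and additive constants.
	\item[(G2)] The relative positions $\sigma(gx_0,hx_0)$ lie within bounded distance of a finite union of $k$-dimensional subspaces of $\RR^N$.
\end{itemize}

For a split semisimple group with simple roots $\alpha_1,\ldots,\alpha_k$, let $u_\gamma(t)$ $(t \in F)$ denote the root elements, and put $u_j := u_{\alpha_j}$.
Define words $W_j(t)$ in the root elements by
\begin{equation}\label{eqn:word}
W_1(t) := u_1(t), \qquad W_j(t) := W_{j-1}(t)\, u_j(1)\, W_{j-1}(t)^{-1}\, u_j(-1).
\end{equation}
Let $w(t)$ be the group element represented by $W(t) := W_k(t)$.

\begin{Lem}\label{lem:split}
	Suppose that $k \geq 2$.
	Then ${\bf G}$ contains a split semisimple subgroup of rank $k$, of type A, C, D or E,
	whose simple roots can be numbered so that $t \mapsto w(t)$ is an injective homomorphism on $(F,+)$.
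\end{Lem}
\begin{proof}
	By \cite[Th\'eor\`eme 7.2]{BorelTits}, ${\bf G}$ contains a split subgroup whose root system consists of the non-multipliable relative roots.
	This system is reduced and irreducible of rank $k$.
	In types $B_k$ $(k \geq 3)$, $F_4$ and $G_2$, we pass to the subgroup generated by the long root groups, which has type $D_k$, $D_4$ and $A_2$, respectively.

	In the simply laced case, number the simple roots so that each $\alpha_j$ with $j \geq 2$ is adjacent to an earlier one.
	The commutator formula gives $w(t) = u_{\alpha_1 + \cdots + \alpha_k}(\pm t)$.

	In type $C_k$, let $\alpha_1$ be the long simple root, and number along the diagram.
	Then $u_1(t)$ is the element $tE_{11}$ of the additive group of symmetric $k \times k$ matrices, which is the radical of the Siegel parabolic subgroup.
	For $j \geq 2$, the element $u_j(1)$ acts linearly on this group, through the elementary matrix that adds the $j$th basis vector to the $(j-1)$st.
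	Hence $w(t)$ is linear in $t$, and its $(1,k)$ entry is $\pm t$.
\end{proof}

\begin{Ex}
	For $\SL_n$ we have $u_j(t) = 1 + tE_{j,j+1}$ and $w(t) = 1 + tE_{1n}$.
\end{Ex}

We fix the subgroup of Lemma~\ref{lem:split}. Let $U$ be the group generated by its positive root elements over $F$.
Every $g \in U$ is uniquely a product $\prod_{\gamma > 0} u_\gamma(t_\gamma)$ in a fixed order,
and $\pi_j(g) := t_{\alpha_j}$ is a homomorphism $U \to F$.
Since $w(t)$ is a commutator, $\pi_j(w(t)) = 0$ for all $j$.

Regard a root $\gamma = \sum_j n_j\alpha_j$ as the linear form $\gamma(\xi) = \sum_j n_j \xi_j$ on $\RR^k$.
There are $b \in F$ with $|b| > 1$ and elements $s_1,\ldots,s_k$ of the split torus such that $\alpha_i(s_j)$ is $b$ for $i = j$ and $1$ otherwise.
For $\xi \in \RR^k$, put $s(\xi) := \prod_j s_j^{\lfloor \xi_j \rfloor}$. Then
\[
s(\xi)\, u_\gamma(t)\, s(\xi)^{-1} = u_\gamma(b^{\gamma(\lfloor \xi \rfloor)} t).
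\]
Let $C$ be a convex cone of linear forms generated by some positive roots.
We say that $g \in U$ is {\em supported in $C$} if $t_\gamma = 0$ for all $\gamma \notin C$.
\begin{itemize}
	\item[(U1)] Let $g$ range over the elements of a compact subset of $U$ that are supported in $C$, and let $\xi$ satisfy $\gamma(\xi) \leq 0$ for all $\gamma \in C$.
	Then $s(\xi) g s(\xi)^{-1}$ stays in a compact subset of $U$.
	\item[(U2)] For each $g \in U \setminus \{1\}$ there is $c > 0$ such that $\ell(s(t{\bf 1})\, g\, s(t{\bf 1})^{-1}) \geq ct$ for all large $t$.
\end{itemize}
Property (U2) holds because the nonzero matrix $g - 1$ is a sum of weight vectors whose weights are nonempty sums of simple roots.

\section{Embeddings into spaces of larger rank}\label{sec:main}

Let $X$ and $Y_i$ be as in Theorem~\ref{thm:main}, and suppose that a quasi-isometric embedding is given.
By (G1), we replace $X$ by $G$, and each $Y_i$ by an orbit in ${\cal N}_i := {\cal N}(K_i^{N_i})$.
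We count $\RR^d$ as $d$ further factors ${\cal N}(\RR^1) = \RR$, each of rank one.
Thus we have a map $f = (f_i): G \to \prod_i {\cal N}_i$ with
\begin{equation}\label{eqn:qi}
L^{-1}\ell(g^{-1}h) - L \leq d(f(g),f(h)) \leq L\, \ell(g^{-1}h) + L,
\end{equation}
where $d$ on the product is the maximum over the factors.
After a bounded change, $f$ is constant on the cells of a locally finite Borel partition of $G$.
So $f$ is Borel and takes finitely many values on each compact set.

For $g \in G$, the image of the flat through $g$ is the map
\[
\psi_g(\xi) := f(g\, s(\xi)^{-1}) \quad (\xi \in \RR^k).
\]
After enlarging $L$, every $\psi = \psi_g$ satisfies
\begin{equation}\label{eqn:lip}
d(\psi(\xi),\psi(\xi')) \leq L(\|\xi - \xi'\| + 1).
\end{equation}

\subsection{From flats to skeletons}\label{subsec:skeleton}

We first show that most flats in a bounded family are mapped close to skeletons, all with the same slopes.

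\begin{Thm}\label{thm:skeleton}
	Let $B \subseteq U$ be a compact neighborhood of $1$.
	There are linear maps $\lambda^i: \RR^k \to \RR^{N_i}$ with $\rank \lambda^i \leq \rank Y_i$,
	and sequences $r = r_\nu \to \infty$, $g_* = g_{*,\nu} \in G$ and Borel sets $\varGamma = \varGamma_\nu \subseteq B$, with the following properties.
	The measure of $B \setminus \varGamma$ tends to $0$.
	For every $g \in \varGamma$ and every $i$, there is $M^i_g \in \GL_{N_i}(K_i)$ such that
	\begin{equation}\label{eqn:skeleton}
	d\left( f_i(g_* g\, s(\xi)^{-1}),\ \langle M^i_g, \lambda^i(\xi) \rangle \right) = o(r),
	\end{equation}
	uniformly in $g \in \varGamma$ and $\xi \in [-r,r]^k$.
\end{Thm}

A map $\psi: \RR^k \to {\cal N}$ is said to be {\em $\eta$-straight at scale $\rho$} if, for every $\xi \in [-\rho,\rho]^k$ and every $j$,
there is a line $y$ with $d(\psi(\xi + te_j), y(t)) \leq \eta\rho$ for all $|t| \leq \rho$.
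A map to $\prod_i {\cal N}_i$ is $\eta$-straight if all its components are.
Theorem~\ref{thm:skeleton} rests on two lemmas, whose proofs are postponed.

\begin{Lem}\label{lem:straight}
	For every $\eta > 0$ there are $\rho \geq 1/\eta$ and $g_* \in G$ such that
	$\psi_{g_*g}$ is $\eta$-straight at scale $\rho$ for all $g \in B$ outside a Borel set of measure at most $\eta$.
\end{Lem}

\begin{Lem}\label{lem:flat}
	Let $0 < \theta < 1$, $\rho \geq \theta^{-2}$ and $r := \theta\rho$.
	Suppose that $\psi: \RR^k \to {\cal N}(K^N)$ satisfies (\ref{eqn:lip}) and is $\theta^2$-straight at scale $\rho$.
	Then there are $M \in \GL_N(K)$ and a linear map $\lambda: \RR^k \to \RR^N$ with $\|\lambda\| = O(1)$ such that
	\[
	d(\psi(\xi), \langle M,\lambda(\xi) \rangle) = O(\theta r) \quad (\xi \in [-r,r]^k).
	\]
	The implied constants depend only on $L,k,N,K$.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
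	Let $\theta = \theta_\nu \to 0$. Apply Lemma~\ref{lem:straight} with $\eta = \theta^2$, and let $\varGamma$ be the complement in $B$ of the exceptional set.
	Put $r := \theta \rho \geq 1/\theta$. Fix a factor and omit its index.
	For each $g \in \varGamma$, Lemma~\ref{lem:flat} applied to $\psi_{g_*g}$ gives $M_g$ and $\lambda_g$.

	We compare the data $(M,\lambda)$ and $(M',\lambda')$ of two elements $g,g' \in \varGamma$.
	By (U1) and (\ref{eqn:qi}), we have $d(\langle M,\lambda(\xi)\rangle, \langle M',\lambda'(\xi) \rangle) = O(\theta r)$ for $\xi \in [-r,0]^k$.
	Let $T := M^{-1}M'$, and choose a permutation $\tau$ with $\prod_a |T_{a\tau(a)}| \geq |\det T|/N!$.
	For $\xi \in [-r,0]^k$, consider the numbers
	\[
	\delta_a(\xi) := \lambda'_{\tau(a)}(\xi) - \lambda_a(\xi) - \log |T_{a \tau(a)}|.
	\]
	By (ord), each of them is at least $-O(\theta r)$. By (val), their sum is at most $O(\theta r)$.
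	Hence $|\delta_a(\xi)| = O(\theta r)$ for each $a$.
	Subtracting $\delta_a(0)$, we see that the coefficients of $\lambda'_{\tau(a)} - \lambda_a$ are $O(\theta)$.

	Thus, after permuting the columns of the matrices $M_g$, all $\lambda_g$ agree up to $O(\theta)$.
	They are bounded, so along a subsequence they converge uniformly to one linear map $\lambda$. This gives (\ref{eqn:skeleton}).

	For $\xi \in [-1,1]^k$, take the relative position of the images of $0$ and $r\xi$, and divide it by $r$.
	By (pos) and (\ref{eqn:skeleton}), it converges to the decreasing rearrangement of $\lambda(\xi)$.
	By (G2), the set $\lambda([-1,1]^k)$ therefore lies in a finite union of subspaces of dimension $\rank Y_i$.
	Hence $\rank \lambda \leq \rank Y_i$.
\end{proof}

We now supply the two proofs.

\begin{proof}[Proof of Lemma~\ref{lem:straight}]
	Give $\prod_i {\cal N}_i$ the $\ell^2$-product of the metrics $d_2$, again denoted by $d_2$. It is CAT(0) by (geo).
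	By (U1), there is a compact set $B_1 \subseteq U$ containing $B\, s(z)^{-1} B\, s(z)$ for all $z \in \ZZ^k$ with nonnegative entries.
	We choose large integers $n,P,Q$, in this order.
	Let $h := h_1 s(z)^{-1}$, where $h_1 \in B_1$ and $z \in \{0,\ldots,Q\}^k$ are independent and uniformly distributed. Put
	\[
	E_l := n^{-2l} \sum_{j=1}^k {\bf E}\left[ d_2(\psi_h(0), \psi_h(2n^l e_j))^2 \right] \quad (l = 0,1,\ldots,P).
	\]
	By (\ref{eqn:lip}), we have $0 \leq E_l \leq C$ for a constant $C$ independent of $n,P,Q$.
	Choose $l \in \{1,\ldots,P\}$ with $E_{l-1} - E_l \leq C/P$, and put $\rho := n^l$.

	For $\xi \in (\rho/n)\ZZ^k \cap [-\rho,\rho]^k$ and an index $j$, define
	\[
	y_a := \psi_h(\xi + (2a/n - 1)\rho\, e_j), \qquad
	\Delta(\xi,j) := n \sum_{a=1}^n d_2(y_{a-1},y_a)^2 - d_2(y_0,y_n)^2 \geq 0.
	\]
	Translating the argument of $\psi_h$ by an integer vector amounts to translating $z$.
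	As $Q \to \infty$, a bounded translation changes the law of $z$ by $o(1)$ in total variation. So, for large $Q$,
	\[
	\sum_j {\bf E}[\Delta(\xi,j)] = \rho^2 (E_{l-1} - E_l) + o(1) \leq 2C\rho^2/P.
	\]
	By Markov's inequality, all $\Delta(\xi,j)$ are at most $(\rho/n)^2$, except with probability at most $\epsilon := 2Cn^2(2n+1)^k/P$.

	Let $y: [0,1] \to \prod_i {\cal N}_i$ be the geodesic from $y_0$ to $y_n$, and let $t = a/n$.
	The CAT(0) inequality and the Cauchy--Schwarz inequality give
	\[
	d_2(y_a,y(t))^2 \leq (1-t)\, d_2(y_0,y_a)^2 + t\, d_2(y_a,y_n)^2 - t(1-t)\, d_2(y_0,y_n)^2 \leq \Delta(\xi,j).
	\]
	Together with (\ref{eqn:lip}), this shows that $\psi_h$ is $O(1/n)$-straight at scale $\rho$, except with probability $\epsilon$.
	We fix $n \geq 1/\eta$ so large that this implies $\eta$-straightness.
	Straightness depends only on finitely many values of $f$, so it is a Borel condition.

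	Finally let $g_* := h_0 s(z)^{-1}$, with $h_0$ uniform in $B$.
	For each fixed $g \in B$ we have $g_* g = h_0 \left(s(z)^{-1} g s(z)\right) s(z)^{-1}$.
	So the law of $g_*g$ is at most a constant times the law of $h$, the constant being the ratio of the measures of $B_1$ and $B$.
	By Fubini's theorem, there is a value of $g_*$ whose exceptional set has measure $O(\epsilon)$. This is at most $\eta$ if $P$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
	Note that $\theta^2\rho = \theta r \geq 1$, so constants can be absorbed into $O(\theta r)$.
	By rescaling basis vectors, we may write each approximating line as $t \mapsto \langle M, t\sigma \rangle$, at the cost of an error $O(1)$.
	By (\ref{eqn:lip}), all slopes are $O(1)$.

	\begin{Clm}
		For each $j$ there are at most $N$ linear operators $P^j_I$ on $K^N$ with $\sum_I P^j_I = 1$, and real numbers $\mu^j_I, \kappa_j = O(1)$,
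		such that for all $\xi \in [-r,r]^k$, $|t| \leq r$ and $v \in K^N$,
		\begin{align}
		\psi(\xi + te_j)(P^j_I v) &\leq \exp(t\mu^j_I + O(\theta r))\ \psi(\xi)(v), \label{eqn:proj} \\
		\vol \psi(\xi + te_j) &= \vol \psi(\xi) + t\kappa_j + O(\theta r). \label{eqn:volume}
		\end{align}
	\end{Clm}
	\begin{proof}
		Let $\langle M,t\sigma \rangle$ approximate $\psi(te_j)$, and let $\langle M',t\sigma' \rangle$ approximate $\psi(\xi + te_j)$.
		These lines are within distance $C_1 r$ of each other for $|t| \leq \rho$, where $C_1 = O(1)$.
		By (val), $\sum_a \sigma'_a = \sum_a \sigma_a + O(\theta)$. This gives (\ref{eqn:volume}) with $\kappa_j := \sum_a \sigma_a$.
		By (ord) at $t = \pm\rho$, the matrix $T := M^{-1}M'$ satisfies
		\begin{equation}\label{eqn:decay}
		|T_{ac}|,\ |(T^{-1})_{ca}| \leq \exp(C_1 r - \rho\,|\sigma_a - \sigma'_c|).
		\end{equation}

		Let $C_2$ be a large constant, and let $I$ run over the connected components of $\bigcup_a [\sigma_a - C_2\theta, \sigma_a + C_2\theta]$.
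		Each $I$ has length $O(\theta)$. Let $\mu^j_I$ be one of the $\sigma_a$ in $I$.
		Let $D_I$ be the diagonal $0,1$-matrix that selects the indices $a$ with $\sigma_a \in I$, and put $P^j_I := MD_IM^{-1}$.
		These data do not depend on $\xi$.

		Let $D'_I$ select the indices $c$ with $\sigma'_c \in I$.
		The $(a,c)$ entry of $D_IT - TD'_I$ is $\pm T_{ac}$ if exactly one of $\sigma_a,\sigma'_c$ lies in $I$, and is zero otherwise.
		In the former case $|\sigma_a - \sigma'_c| \geq C_2\theta$. Hence (\ref{eqn:decay}) gives
		\[
		\| M'^{-1} P^j_I M' - D'_I \| = \| T^{-1}(D_IT - TD'_I) \| \leq N \exp((2C_1 - C_2) r).
		\]
		For $|t| \leq r$, the operator $M'D'_IM'^{-1}$ has norm at most $\exp(t\mu^j_I + O(\theta r))$ as a map from $\langle M',0 \rangle$ to $\langle M',t\sigma' \rangle$.
		Its difference from $P^j_I$ has norm at most $N^2\exp((2C_1 - C_2 + \|\sigma'\|)r)$.
		This is at most $N^2 \exp(t\mu^j_I)$ once $C_2 \geq 2C_1 + \|\sigma\| + \|\sigma'\|$. So (\ref{eqn:proj}) holds.
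	\end{proof}

	For a tuple ${\bf I} = (I_1,\ldots,I_k)$, put $P_{\bf I} := P^1_{I_1} \cdots P^k_{I_k}$ and $\mu_{\bf I}(\xi) := \sum_j \mu^j_{I_j}\xi_j$.
	Apply (\ref{eqn:proj}) for $j = 1,2,\ldots,k$ in turn, each time setting the $j$th coordinate to zero. We obtain
	\begin{equation}\label{eqn:peel}
	\psi(\xi)(P_{\bf I}v) \leq \exp(\mu_{\bf I}(\xi) + O(\theta r))\ \psi(0)(v) \quad (\xi \in [-r,r]^k).
	\end{equation}
	No commutation between the operators is needed here.

	Choose $M_0$, with columns $v_1,\ldots,v_N$, such that $d(\psi(0), \langle M_0,0\rangle) = O(1)$.
	We have $\sum_{\bf I} P_{\bf I} = 1$, with at most $N^k$ terms.
	By multilinearity of the determinant, there are ${\bf I}_1,\ldots,{\bf I}_N$ such that the matrix $M$ with columns $P_{{\bf I}_a}v_a$
	satisfies $|\det M| \geq N^{-kN}|\det M_0|$.
	Put $\lambda_a := \mu_{{\bf I}_a}$ and $y(\xi) := \langle M,\lambda(\xi) \rangle$. By (\ref{eqn:peel}), there is a constant $C_3$ with
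	\begin{equation}\label{eqn:below}
	\psi(\xi) \preceq y(\xi)^{+C_3\theta r} \quad (\xi \in [-r,r]^k).
	\end{equation}

	It remains to compare valuations. Let $\delta(\xi) := \vol y(\xi) - \vol \psi(\xi)$.
	The bound on $\det M$ gives $\delta(0) \leq O(1)$.
	By (\ref{eqn:volume}), $\delta$ is affine up to $O(\theta r)$. Hence $\delta(\xi) + \delta(-\xi) \leq O(\theta r)$.
	By (\ref{eqn:below}), $\delta(-\xi) \geq -NC_3\theta r$. Therefore $\delta(\xi) \leq O(\theta r)$.
	Now (rc), applied to (\ref{eqn:below}), gives $d(\psi(\xi),y(\xi)) = O(\theta r)$.
\end{proof}

\subsection{From skeletons to unipotent matrices}\label{subsec:unipotent}

We keep the data of Theorem~\ref{thm:skeleton}, and let $\nu \to \infty$.
A family of matrices depending on $\nu$ is called {\em moderate} if their norms are at most $\exp(o(r))$.
We write $S \approx S'$ if $\|S - S'\| \leq \exp(-cr)$ for some $c > 0$ and all large $\nu$.
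Both bounds are required to be {\em uniform in all other parameters}, such as $g \in \varGamma$.
A fixed polynomial in moderate matrices is moderate, and respects the relation $\approx$.

\begin{Lem}\label{lem:unipotent}
	For each factor $i$ there are a group ${\cal U}^i \subseteq \GL_{N_i}(K_i)$ of unipotent matrices,
	and moderate families $Z^i_g \in {\cal U}^i$ $(g \in \varGamma)$ and $A^i_j(y) \in {\cal U}^i$ $(1 \leq j \leq k,\ y \in \pi_j(\varGamma))$, with the following properties.
	\begin{itemize}
		\item[{\rm (1)}] If $g$ and $g' = g\,u_j(t)$ lie in $\varGamma$, then
		$(Z^i_g)^{-1} Z^i_{g'} \approx A^i_j(\pi_j(g))^{-1} A^i_j(\pi_j(g) + t)$.
		\item[{\rm (2)}] If $\rank Y_i < k$, then there is $j$ such that $A^i_j$ is identically $1$.
		\item[{\rm (3)}] Fix $h \in U \setminus \{1\}$. There is no sequence $g = g_\nu$ such that $g, gh \in \varGamma$ and $Z^i_g \approx Z^i_{gh}$ for all $i$.
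	\end{itemize}
\end{Lem}
\begin{proof}
	Fix a factor and omit its index. The components $\lambda_1,\ldots,\lambda_N$ of $\lambda$ are linear forms on $\RR^k$.
	For a convex cone $C \ni 0$ of linear forms, let
	\[
	{\cal A}(C) := \{ S \in K^{N \times N} \mid S_{ac} = 0 \mbox{ whenever } \lambda_a - \lambda_c \notin C \}.
	\]
	This is an algebra. Let $\pr_C$ be the projection onto it that deletes the other entries.
	We use the cone $C_+$ generated by all positive roots, the rays $\RR_+\alpha_j$, and the cones $C_j$ generated by the positive roots other than $\alpha_j$.
	Note that $C_j \cap \RR_+\alpha_j = \{0\}$.
	Write $\pr_+$, $\pr_j$ and $\pr_0$ for the projections belonging to $C_+$, $\RR_+\alpha_j$ and $\{0\}$.
	Since $\RR_+\alpha_j$ and $\{0\}$ are faces of $C_+$, the maps $\pr_j$ and $\pr_0$ are ring homomorphisms on ${\cal A}(C_+)$.
	The group ${\cal U} := \{ S \in {\cal A}(C_+) \mid \pr_0 S = 1\}$ is unipotent,
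	because it becomes triangular when the indices are sorted by $\lambda_a({\bf 1})$.
	The inverse on ${\cal U}$ is given by a polynomial.

	For $g,g' \in \varGamma$, put $T(g,g') := M_g^{-1}M_{g'}$.
	Let $C$ be one of $C_+$, $\RR_+\alpha_j$, $C_j$, and suppose that $g^{-1}g'$ is supported in $C$.
	Let $\xi \in [-r,r]^k$ satisfy $\gamma(\xi) \leq 0$ for all $\gamma \in C$.
	By (U1), (\ref{eqn:qi}), (\ref{eqn:skeleton}) and (ord),
	\[
	|T(g,g')_{ac}| \leq \exp\left(-(\lambda_a - \lambda_c)(\xi) + o(r)\right).
	\]
	Taking $\xi = 0$ shows that $T(g,g')$ is moderate.
	If $\lambda_a - \lambda_c \notin C$, then by separation we can take $\xi = r\xi_0$ with a fixed $\xi_0$ such that $(\lambda_a - \lambda_c)(\xi_0) > 0$. Hence
	\begin{equation}\label{eqn:support}
	T(g,g') \approx \pr_C T(g,g') \quad \mbox{if $g^{-1}g'$ is supported in $C$}.
	\end{equation}
	For $C = C_+$ this applies to all $g,g' \in \varGamma$.

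	Fix $g_0 \in \varGamma$, and put $D_g := \pr_0 T(g_0,g)$.
	By (\ref{eqn:support}), we have $\pr_+ T(g_0,g) \cdot \pr_+ T(g,g_0) \approx 1$, and hence $D_g \cdot \pr_0 T(g,g_0) \approx 1$.
	So, for large $\nu$, the matrix $D_g$ is invertible with moderate inverse. Define
	\[
	Z_g := \pr_+ T(g_0,g) \cdot D_g^{-1} \in {\cal U}.
	\]
	Then
	\begin{equation}\label{eqn:ZT}
	Z_g^{-1}Z_{g'} \approx D_g\, T(g,g')\, D_{g'}^{-1}.
	\end{equation}
	Multiplication by elements of ${\cal A}(\{0\})$ commutes with $\pr_C$. So (\ref{eqn:support}) also holds for $Z_g^{-1}Z_{g'}$ in place of $T(g,g')$.

	(1). If $\pi_j(g) = \pi_j(g')$, then $g^{-1}g'$ is supported in $C_j$.
	So $\pr_j(Z_g^{-1}Z_{g'}) \approx \pr_0(Z_g^{-1}Z_{g'}) = 1$, that is, $\pr_j Z_g \approx \pr_j Z_{g'}$.
	For $y \in \pi_j(\varGamma)$, choose $g \in \varGamma$ with $\pi_j(g) = y$, and put $A_j(y) := \pr_j Z_g$.
	Then $\pr_j Z_g \approx A_j(\pi_j(g))$ for every $g \in \varGamma$.
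	If now $g' = g\,u_j(t)$, then $g^{-1}g'$ is supported in $\RR_+\alpha_j$. Therefore
	\[
	Z_g^{-1}Z_{g'} \approx \pr_j(Z_g^{-1}Z_{g'}) = (\pr_j Z_g)^{-1} \pr_j Z_{g'},
	\]
	which proves (1).

	(2). If $\rank Y_i < k$, then $\rank \lambda < k$, so some $\alpha_j$ is not in the span of the $\lambda_a$.
	For this $j$ we have $\pr_j = \pr_0$, and hence $A_j = 1$.

	(3). Put $g' := gh$, and suppose that $Z_g \approx Z_{g'}$ in every factor.
	By (\ref{eqn:ZT}), there is $c_0 > 0$ such that, in every factor, the $(a,c)$ entries of $T(g,g')$ and $T(g',g)$ with $\lambda_a \neq \lambda_c$
	have absolute value at most $\exp(-c_0r)$. The other entries are moderate.
	Let $\xi := c_1 r{\bf 1}$, where $c_1 \in (0,1)$ is so small that $|(\lambda_a - \lambda_c)(\xi)| \leq c_0 r$ for all $a,c$ and all factors.
	By the converse part of (ord), we get $d(\langle M_g,\lambda(\xi)\rangle, \langle M_{g'},\lambda(\xi)\rangle) = o(r)$ in every factor.
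	Then (\ref{eqn:skeleton}) and (\ref{eqn:qi}) give $\ell(s(\xi)\,h\,s(\xi)^{-1}) = o(r)$. This contradicts (U2).
\end{proof}

\subsection{From unipotent matrices to the rank and the field}\label{subsec:field}

By Lemma~\ref{lem:unipotent}~(1), the change of $Z_g$ along a word in the elements $u_j(t)$ depends on the starting point $g$ only through the values $\pi_j(g)$.
We apply this to the word $W(t)$, which does not change these values.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Suppose that no factor satisfies the conclusion. Then every factor $i$ falls under one of the following cases.
	\begin{itemize}
		\item[(a)] $\rank Y_i < k$.
		\item[(b)] $\chr K_i = p_i > 0$ and $\chr F \neq p_i$.
		\item[(c)] $\chr K_i = 0$ and $\chr F > 0$.
		\item[(d)] $\chr K_i = \chr F = 0$, and the two absolute values are inequivalent on $\QQ$.
	\end{itemize}
	Let $t_*$ be the product of the integers $p_i^{N_i}$ over the factors in case (b), where the empty product is $1$. It is nonzero in $F$.
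	For each factor in case (d), choose positive integers $b_i,c_i$ such that $q_i := b_i/c_i$ satisfies $|q_i|_F \leq 1 < |q_i|_{K_i}$.
	This is possible by weak approximation.
	Let $J$ be an integer larger than $t_*$, $\chr F$ and all $b_i,c_i$.

	Put $D_0 := \{t \in F \mid |t| \leq \max(1,|t_*|)\}$.
	Choose a closed ball $D \subseteq F$ centered at $0$ that contains $nD_0$ for all integers $0 \leq n \leq J$, and put $D' := D + D$.
	Let $B_0$ be a compact neighborhood of $1$ in $U$.
	Choose a compact set $B \subseteq U$ that contains $g\,w(a)\,h$ for all $g \in B_0$, all $a,t \in D'$, and all initial segments $h$ of the word $W(t)$,
	including the empty and the full one.
	Apply Theorem~\ref{thm:skeleton} and Lemma~\ref{lem:unipotent} to this $B$.

	\paragraph{A good base point.}
	Given $g \in B_0$, call a pair $(a,t) \in D' \times D'$ {\em good} if $g\,w(a)\,h \in \varGamma$ for all initial segments $h$ of $W(t)$.
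	The word has bounded length, and right translations preserve the measure.
	So each fixed pair is good for all $g \in B_0$ outside a set of measure $o(1)$, uniformly in the pair.
	By Fubini's theorem, we can fix $g = g_\nu \in B_0$ such that both of the following sets have measure $o(1)$:
	the set of pairs that are not good, and the set of $a \in D$ for which $(a,t_*)$ is not good.

	Fix a factor and omit its index. Put $\varphi(a) := Z_{g\,w(a)}$ whenever $g\,w(a) \in \varGamma$.
	Let $(a,t)$ be good. Read the word $W(t)$ letter by letter, starting from $g\,w(a)$, and apply Lemma~\ref{lem:unipotent}~(1) to each letter.
	Since $w(a)w(t) = w(a+t)$, we obtain
	\begin{equation}\label{eqn:hol}
	\varphi(a)^{-1}\varphi(a+t) \approx \hol(t).
	\end{equation}
	Here $\hol(t)$ is the ordered product, over the letters $u_j(\tau)$ of $W(t)$, of the matrices $A_j(y)^{-1}A_j(y+\tau)$,
	where $y$ is $\pi_j(g)$ plus the sum of the parameters of the earlier letters with index $j$.
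	It does not depend on $a$, because $\pi_j(w(a)) = 0$.

	\paragraph{An approximate homomorphism.}
	Formula (\ref{eqn:hol}) is available only for most $t$. We now extend it to every $t \in D$.
	Let $S_t$ be the set of $a \in D$ such that both $(a,\tau)$ and $(a+\tau,t-\tau)$ are good for more than half of all $\tau \in D$, in the sense of measure.
	The map $(a,\tau) \mapsto (a+\tau,t-\tau)$ preserves the measure and sends $D \times D$ into $D' \times D'$.
	So $D \setminus S_t$ has measure $o(1)$, uniformly in $t \in D$.
	The sets $S_t$ are the same for all factors.

	Any two elements $a,a' \in S_t$ admit a common $\tau$. Then (\ref{eqn:hol}) gives
	\[
	\varphi(a)^{-1}\varphi(a+t) \approx \hol(\tau)\hol(t-\tau) \approx \varphi(a')^{-1}\varphi(a'+t).
	\]
	Define $\chi(t) := \varphi(a)^{-1}\varphi(a+t) \in {\cal U}$, using one chosen $a \in S_t$.
	This is a moderate family with $\chi(0) = 1$, and
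	\begin{equation}\label{eqn:chi}
	\chi(t) \approx \varphi(a)^{-1}\varphi(a+t) \quad (t \in D,\ a \in S_t).
	\end{equation}
	Suppose that $t,t',t+t' \in D$. At least a quarter of all $a \in D$ satisfy $a + t \in D$.
	So, for large $\nu$, there is $a \in S_t \cap S_{t+t'}$ with $a + t \in S_{t'}$. By (\ref{eqn:chi}), we get $\chi(t+t') \approx \chi(t)\chi(t')$.
	In particular,
	\begin{equation}\label{eqn:power}
	\chi(nt) \approx \chi(t)^n \quad (t \in D_0,\ 0 \leq n \leq J).
	\end{equation}

	\paragraph{The four cases.}
	Choose $a \in S_{t_*}$ such that $(a,t_*)$ is good. We show that $\varphi(a) \approx \varphi(a+t_*)$ in every factor.
	By (\ref{eqn:hol}) and (\ref{eqn:chi}), it suffices to show $\hol(t_*) = 1$ or $\chi(t_*) \approx 1$.

	Case (a). By Lemma~\ref{lem:unipotent}~(2), some $A_j$ is identically $1$.
	So deleting the letters with index $j$ from $W(t_*)$ does not change the product that defines $\hol(t_*)$.
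	Nor does the cancellation of two adjacent letters $u_{j'}(\tau)\,u_{j'}(-\tau)$.
	By (\ref{eqn:word}), these operations reduce $W(t_*)$ to the empty word. Hence $\hol(t_*) = 1$.

	Case (b). Write $t_* = p^N n$ with a positive integer $n$, where $p = \chr K$.
	A unipotent $N \times N$ matrix $S$ over $K$ satisfies $S^{p^N} = 1 + (S-1)^{p^N} = 1$.
	By (\ref{eqn:power}), we have $\chi(t_*) \approx \chi(1)^{p^N n} = 1$.

	In the remaining two cases $K$ has characteristic zero.
	The logarithm of a unipotent matrix and the exponential of a nilpotent matrix are then given by fixed polynomials.
	Put $H(t) := \log \chi(t)$. This is a moderate family, and (\ref{eqn:power}) gives
	\[
	H(nt) \approx nH(t) \quad (t \in D_0,\ 0 \leq n \leq J).
	\]
	It suffices to show $H(t_*) \approx 0$.

	Case (c). With $p = \chr F$, we have $pH(t_*) \approx H(pt_*) = H(0) = 0$. Since $p \neq 0$ in $K$, we get $H(t_*) \approx 0$.

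	Case (d). For $t \in D_0$ we have $q_it \in D_0$ and $c_iH(q_it) \approx H(b_it) \approx b_iH(t)$.
	So $H(q_it) \approx q_iH(t)$, uniformly on $D_0$.
	For each $\nu$, the number $\Lambda := \sup_{t \in D_0}\|H(t)\|$ is finite. For some $c > 0$ and all large $\nu$, it therefore satisfies
	\[
	|q_i|_{K}\, \Lambda \leq \Lambda + \exp(-cr).
	\]
	Since $|q_i|_K > 1$ is a constant, $\Lambda = O(\exp(-cr))$. In particular $H(t_*) \approx 0$.

	Thus $g\,w(a)$ and $g\,w(a)\,w(t_*)$ lie in $\varGamma$, and their matrices $Z$ agree up to $\approx$ in every factor.
	Since $w(t_*) \neq 1$ by Lemma~\ref{lem:split}, this contradicts Lemma~\ref{lem:unipotent}~(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
	In each statement, necessity follows from Theorem~\ref{thm:main}. We construct the embeddings.

	(1). For rank one, use Theorem~\ref{thm:rankone}.
	Suppose that $F$ and $K$ are finite extensions of the same local field $F_0$, and put $e := [F:F_0]$.
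	Restriction and extension of scalars give
	\[
	{\bf G}(F) \subseteq \SL_N(F) \subseteq \SL_{Ne}(F_0) \subseteq \SL_{Ne}(K).
	\]
	Each inclusion changes $\log\|g\|$ by at most multiplicative and additive constants.
	By (G1), the composition induces a quasi-isometric embedding $X \to X_{Ne}(K)$.

	(2). Use in the same way the inclusion $\SL_n(F) \subseteq \SL_{n_i}(K_i)$.

	(3). By Lemma~\ref{lem:split}, the group of $Y_i$ contains a split subgroup of type $A_2$ or $C_2$.
	So it receives an algebraic homomorphism with finite kernel from $\SL_3(\RR)$ or from ${\rm Sp}_4(\RR)$.
	By (G1), this induces a quasi-isometric embedding of the corresponding symmetric space.
	In the second case, compose it with the quasi-isometric embedding of $X_3(\RR)$ into the symmetric space of ${\rm Sp}_4(\RR)$ constructed in \cite[Section 2]{FW}.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

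\paragraph{What is not decided.}
Theorem~\ref{thm:main} does not classify all pairs of spaces that admit an embedding.
It sees the type of the field but not its degree, so it does not determine the least $n$ for which $X_3(\CC)$ embeds into $X_n(\RR)$.
It also sees only the rank of the root system.
Fisher and Whyte suggest that a quasi-isometric embedding may force the existence of an {\em $AN$-map},
that is, an embedding of the solvable groups in the Iwasawa decompositions~\cite[Section 5]{FW}.
Lemma~\ref{lem:unipotent} produces an approximate map from $U$ to a unipotent group that respects the simple root directions.
We have extracted a homomorphism from it only along the subgroup $w(F)$.
That suggestion, and the cancellation of $\RR^d$ outside the cases of Theorem~\ref{thm:iff}, are not settled here.

\paragraph{Exotic buildings.}
On the side of the source we used root groups, so the buildings of dimension two that do not come from algebraic groups are not covered.
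In type $\tilde A_2$ these correspond to uniform modular lattices of uniform-rank three~\cite{Hirai}, where one can pass between skeletons by joins and meets alone.
Lattices acting cocompactly on such exotic buildings are not linear~\cite{BCL}.
It would be interesting to know whether the geometric counterpart holds:
{\em can an exotic locally finite thick $\tilde A_2$-building with a cocompact lattice embed quasi-isometrically into some $X_n(K)$?}

\end{document}
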